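# Absolutely continuous spectrum implies dispersion in 1D

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every absolutely continuous state of a bounded Jacobi matrix tends to zero in the sup norm under the Schrödinger evolution. The same holds for finite energy states of a Schrödinger operator on the line with any bounded potential. No rate holds in general, but a fractional derivative of the local spectral densities gives a power rate. For almost periodic Jacobi matrices with purely absolutely continuous hull, the $\ell^1\to\ell^\infty$ norm of the propagator tends to zero. The method is stationary phase, with the logarithm of the Green function in the role of the quasimomentum.

## §1 Introduction

Let $H$ be an operator of one of the following two kinds.

- **(J)** A Jacobi matrix $(H\psi)_n=a_{n-1}\psi_{n-1}+b_n\psi_n+a_n\psi_{n+1}$ on $\ell^2(\mathbb Z)$ or $\ell^2(\{0,1,\dots\})$, with $a_n>0$ and $b_n\in\mathbb R$ bounded.
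- **(S)** A Schrödinger operator $-\frac{d^2}{dx^2}+V$ on $L^2(\mathbb R)$, with $V$ real and bounded.

Our main result is:

**Main Theorem.** *Let $\psi$ belong to the absolutely continuous subspace of $H$. In case (S) assume also $\psi\in H^1(\mathbb R)$. Then for every $p\in(2,\infty]$,*
$$\lim_{t\to\pm\infty}\|e^{-itH}\psi\|_p=0 .$$

By the Riemann–Lebesgue lemma, an absolutely continuous state leaves every bounded region. This does not prevent it from travelling as a pulse, as it does under the translation group, or from refocusing far away. The Main Theorem excludes both.

How far the spectral type determines dispersion is a question raised in the introductions of Damanik–Fillman–Young [DFY] and Black–Damanik–Fillman–Young [BDFY]. Continuity of the spectrum is not enough: by [BDFY], a generic limit periodic discrete Schrödinger operator has purely singular continuous spectrum and $\limsup_{t\to\infty}\|e^{-itH}\delta_0\|_\infty=1$. The positive results known to us concern special classes of coefficients:

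- decaying potentials [GS, EKT, HT];
- periodic potentials, by Firsova [F] and Cuccagna [Cu] on the line and by [MZ, DFY] on the lattice;
- small analytic quasiperiodic potentials with Diophantine frequency, by Bambusi and Zhao [BZ];
- limit periodic operators with very fast periodic approximation [BDFY].

Our proof is quantitative, and we state what it gives for Jacobi matrices. Let $\mu_{j,n}=\langle\delta_j,1_{(\cdot)}(H)\delta_n\rangle$ be the spectral measures. First, information at neighbouring sites controls the solution at all sites.

**Theorem 1.1.** *In case (J), suppose that the measures $\mu_{j,0}$, $|j|\le1$, have densities $w_j$ with $\|w_j(\cdot+h)-w_j\|_1\le A|h|^\alpha$ for all $h$, where $0<\alpha\le1$. Then*
$$\|e^{-itH}\delta_0\|_\infty\le C(1+|t|)^{-\alpha^2/6400},$$
*where $C$ depends only on $A$, $\alpha$ and $\|H\|$.*

Next we consider the operator norm. A compact set $\Sigma$ with more than one point is *homogeneous* if, for some $\kappa>0$, $|\Sigma\cap(E-h,E+h)|\ge\kappa h$ for all $E\in\Sigma$ and $0<h\le\operatorname{diam}\Sigma$. The definition of a reflectionless operator is recalled in §8.

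**Theorem 1.2.** *Let $H$ be a bounded Jacobi matrix on $\mathbb Z$ with $\inf a_n>0$. Then $\|e^{-itH}:\ell^1\to\ell^\infty\|\to0$ as $t\to\pm\infty$ in each of the following cases.*

1. *$H$ is almost periodic and every element of its hull has purely absolutely continuous spectrum.*
2. *The spectrum $\Sigma$ of $H$ is homogeneous and $H$ is reflectionless on $\Sigma$.*

*In case (2), if the bounded gaps $g_j$ of $\Sigma$ satisfy $\sum|g_j|^{\vartheta}<\infty$ for some $\vartheta\in(0,1)$, then the norm is $O(|t|^{-\gamma})$ for some $\gamma>0$.*

Case (2) is the class of Sodin and Yuditskii [SY]. Case (1) contains the almost Mathieu operator, $a_n=1$ and $b_n=2\lambda\cos2\pi(n\omega+\theta)$, for all $|\lambda|<1$ and all frequencies $\omega$. Indeed its spectrum is then purely absolutely continuous for every phase [Av].

Our exponents are not optimal, and for the classes listed above the known ones are much better. In the generality of the Main Theorem, however, there is no rate at all.

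**Proposition 1.3.** *Let $\rho(t)>0$ decrease to $0$ as $t\to\infty$. There is a bounded half line Jacobi matrix with purely absolutely continuous spectrum for which no $\psi\ne0$ satisfies $\|e^{-itH}\psi\|_\infty=O(\rho(|t|))$ as $|t|\to\infty$.*

The plan of the proof comes from [Cu]. There the kernel of the propagator is an oscillatory integral. Its amplitude is bounded by moving off the real axis. Its phase is controlled through the representation of the quasimomentum by a positive measure. That representation, following Korotyaev [K], makes the derivative of the quasimomentum strictly convex on each band; see also [DFY].

A general $H$ has no bands and no Bloch functions. But the Green function $G(x,0;z)$ has no zeros in the upper half plane. After a correction, its logarithm defines a function $k(z)$ with nonnegative imaginary part, which we treat as the quasimomentum of the interval $[0,x]$. The kernel at time $t$ is a Fourier transform of $\partial_zG(x,0;z)$ along the line $\operatorname{Im}z=1/t$. We prove two facts about it.

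The first is that, on most energy windows of length $K/t$ with $K$ large, $G(x,0;z)$ either contributes very little or is close to a plane wave $Ae^{i\tau z}$. This is uniform in $x$. We obtain it by comparing the Weyl solution with a solution having constant complex initial data. That device goes back to Breimesser and Pearson [BP] and is used by Remling [R]. The statement is related to the bulk universality theorem of [ELS], which we do not use.

The second is that the stationary windows, those with $\tau$ close to $t$, have small total length. Convexity on the real axis is no longer available, since the measure representing $k$ may have full support. We replace it by a complex form of convexity, which confines $t-k'(z)$ to a sector, up to a small error, on cones above the stationary set. A contour integral then bounds the measure of that set. This step needs sublinear growth of $k$ at infinity, which is what fails for the translation group.

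In §3 we reduce the Main Theorem to Theorem 3.2. We prove that theorem in §4, assuming two lemmas which are proved in §5 and §6. The other statements above are proved in §7–§9.

We fix $R\ge1$ and work with energies in $[-R,R]$. The notations $a\lesssim b$ and $a=O(b)$ involve constants which depend only on $R$ and on a bound for $\|H\|$ in case (J), or for $\|V\|_\infty$ in case (S), unless we say otherwise. By $a\approx b$ we mean $a\lesssim b\lesssim a$. Lebesgue measure is $|\cdot|$. Since $H$ commutes with complex conjugation, we consider only $t>0$.

## §2 Green function, Weyl solution and quasimomentum

We begin with standard facts from function theory, see [G]. A Herglotz function is an analytic function on $\mathbb C_+$ with nonnegative imaginary part. Let $P_h$ be the Poisson kernel, let $d\omega_{E+ih}(s)=P_h(s-E)\,ds$, and let $d(z,z')$ be the distance in the metric $|dz|/\operatorname{Im}z$.

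If $F$ is a nonnegative harmonic function, or the modulus of a Herglotz function, we have Harnack's inequality
$$F(z')\le e^{d(z,z')}F(z).\tag{2.1}$$
If $M$ is a Herglotz function and $0\le h\le1$, we have Kolmogorov's inequality
$$|\{E\in[-R,R]:|M(E+ih)|>\lambda\}|\lesssim|M(i)|/\lambda.\tag{2.2}$$
For $F$ analytic with bounded imaginary part, put $\operatorname{osc}(F,z)=\|F-F(z)\|_{L^2(\omega_z)}$. Then
$$|F(z')-F(z)|\le e^{d(z,z')/2}\operatorname{osc}(F,z),\qquad \operatorname{osc}(F,z)\le\sqrt2\,\|\operatorname{Im}F\|_{L^2(\omega_z)}.\tag{2.3}$$

For the spectral theory that follows see [T1, T2]. The kernel of $(H-z)^{-1}$ is
$$G(x,x';z)=\int\frac{d\mu_{x,x'}(s)}{s-z},\qquad\text{where}\quad\int\frac{|d\mu_{x,x'}(s)|}{1+|s|}\lesssim1.$$
We write $\mu=\mu_{0,0}=w\,ds+\mu_{\rm s}$, with $\mu_{\rm s}$ singular. For $f\in L^2(\mu)$ the vector $f(H)\delta_0$ is well defined, also in case (S), and has norm $\|f\|_{L^2(\mu)}$.

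Put $D\phi=\phi'$ in case (S) and $D\phi(n)=-a_n\phi(n+1)$ in case (J). Consider solutions of $H\phi=z\phi$ to the right of $0$. The Wronskian $\phi_1D\phi_2-\phi_2D\phi_1$ of two solutions is constant, and
$$\operatorname{Im}(\bar\phi D\phi)(x)=\operatorname{Im}(\bar\phi D\phi)(0)-\operatorname{Im}z\,\|\phi\|^2_{(0,x]}.\tag{2.4}$$
Let $\varphi$ be the solution with $\varphi(0)=0$ and $D\varphi(0)=1$. For $z\in\mathbb C_+$ let $\xi$ be the Weyl solution, square integrable at $+\infty$, with $\xi(0)=1$. Put $m(z)=D\xi(0)$. Then
$$\operatorname{Im}(\bar\xi D\xi)(x)=\operatorname{Im}z\,\|\xi\|^2_{(x,\infty)}>0.\tag{2.5}$$
So $m$ is a Herglotz function and $\xi$ never vanishes.

From now on we fix $x\ge0$; the case $x<0$ follows by reflection. No constant will depend on $x$. Put
$$G(z)=G(0,0;z),\qquad u(z)=G(x,0;z)=G(z)\xi(x,z),$$
$$G^D(z)=\varphi(x,z)\xi(x,z),\qquad M_\pm(z)=\tfrac12\big(G(z)+G(x,x;z)\big)\pm u(z).$$
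Here $G^D$ is the diagonal Green function at $x$ of the Dirichlet operator $H^D$ to the right of $0$. The functions $2M_\pm$ are the matrix elements of $(H-z)^{-1}$ at $\delta_0\pm\delta_x$. Thus
$$G,\ -1/G,\ m,\ G^D,\ M_+,\ M_-\quad\text{are Herglotz functions of size }O(1)\text{ at }z=i.\tag{2.6}$$
Since $\partial_z\xi=(H^D-z)^{-1}\xi$, the Cauchy–Schwarz inequality and (2.5) give
$$\operatorname{Im}z\,|\partial_z\xi(x,z)|\le\big(\operatorname{Im}G^D(z)\operatorname{Im}m(z)\big)^{1/2}.\tag{2.7}$$

We have $0<|u|\le\frac12(|M_+|+|M_-|)\le|M_++i|\,|M_-+i|$. Hence the *quasimomentum*
$$k(z)=-i\log\frac{u(z)}{(M_+(z)+i)(M_-(z)+i)}\tag{2.8}$$
is a Herglotz function. We write $q=\operatorname{Im}k$.

**Lemma 2.1.** *There is $Y_0\ge1$, with $Y_0\lesssim 1$, such that $q(iY)\lesssim\sqrt Y\,q(iY_0)+1$ for all $Y\ge Y_0$.*

*Proof.* Put $L(Y)=-\log|u(iY)|$. For $Y\ge1$ we have $M_\pm(iY)=O(1)$, so $0\le q(iY)-L(Y)\lesssim1$. It suffices to show $L(Y)\lesssim\sqrt Y L(Y_0)$.

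In case (J), $u=G\prod_{j=1}^x(-a_{j-1}m_j)$, where $G$ and the $m_j$ are Stieltjes transforms of probability measures on $[-\|H\|,\|H\|]$. Take $Y_0=2\|H\|+2$. For $Y\ge Y_0$, each such transform has modulus between $1/(2Y)$ and $1/Y$ at $iY$. Hence $L(Y_0)\ge(x+1)\log2$ and $L(Y)\le L(Y_0)+(x+1)\log Y$.

In case (S), the Weyl functions of all half lines equal $i\sqrt{iY}+O(Y^{-1/2})$ at $iY$, uniformly in the base point. The ratio $\xi'/\xi$ is such a function and $-1/G$ is a sum of two. So $L(Y)\approx x\sqrt Y+\log Y$ for $Y\ge Y_0$, if $Y_0$ is large. ∎

Finally, put $\widetilde G=(G+i)^{-1}$ and $\widetilde m=(m+i)^{-1}$. These are bounded by $1$. Define
$$\beta(z)^2=\operatorname{osc}(\widetilde G,z)^2+\operatorname{osc}(\widetilde m,z)^2 .$$
The function $\beta$ does not depend on $x$. Since $\operatorname{osc}(F,z)^2=\int|F|^2d\omega_z-|F(z)|^2$, Fatou's theorem gives
$$\lim_{h\downarrow0}\beta(E+ih)=0\quad\text{for almost every }E.\tag{2.9}$$

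## §3 Fourier transform

Let $K$ be large and $t\ge K^6$. We use three heights,
$$y=1/t,\qquad y_0=K/t,\qquad y_1=K^6/t,$$
and for $E\in\mathbb R$ we write $z_0=E+iy_0$ and $z_1=E+iy_1$. Fix a smooth $\chi\ge0$ supported in $[-\frac12,\frac12]$ with $\int\chi=1$. Put
$$\mathcal I(E)=\int\chi(\sigma)\,e^{-ity_0\sigma}\,y\,u'(E+y_0\sigma+iy)\,d\sigma .$$

**Lemma 3.1.** *We have $|\mathcal I(E)|^2\lesssim\operatorname{Im}G(x,x;z_0)\operatorname{Im}G(z_0)$. If $f$ is Lipschitz and supported in $[-R,R]$, then*
$$\Big|\big(e^{-itH}f(H)\delta_0\big)(x)+\frac e{2\pi}\int f(E)e^{-itE}\mathcal I(E)\,dE\Big|\le\frac{C_f}K .$$

*Proof.* Write $E'=E+y_0\sigma$. By the semigroup property of the Poisson kernel,
$$\int\frac{\chi(\sigma)\,y\,d\sigma}{|s-E'-iy|^2}\lesssim P_{y_0+y}(s-E)\lesssim P_{y_0}(s-E).\tag{3.1}$$
Since $u'(z)=\int(s-z)^{-2}d\mu_{x,0}(s)$, the first claim follows from the Cauchy–Schwarz inequality for spectral measures.

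By the residue theorem and $ty=1$,
$$e^{-its}f(s)=-\frac e{2\pi}\iint f(s)\,\chi(\sigma)\,\frac{y\,e^{-itE'}}{(s-E'-iy)^2}\,d\sigma\,dE .$$
Replace $f(s)$ by $f(E)$ on the right. By (3.1) the error is at most a constant times
$$\int|f(s)-f(E)|P_{y_0}(s-E)\,dE\le C_f\frac{y_0\log(1/y_0)}{1+s^2}.$$
Now integrate against $\mu_{x,0}$ and use $y_0\le K^{-5}$. ∎

Put
$$\Omega=\{E\in[-R,R]:\beta(z_1)>K^{-30}\}.$$
The Main Theorem and Theorems 1.1 and 1.2 rest on the next statement, which assumes nothing about the spectral type.

**Theorem 3.2.** *There is $K_0\lesssim1$ such that for all $K\ge K_0$, $t\ge K^6$ and $x\ge0$ there is a set $B\subset[-R,R]$ with $|B|\lesssim K^{-1/8}$ and*
$$|\mathcal I(E)|\lesssim1/K\qquad\text{for all }E\in[-R,R]\setminus(B\cup\Omega).$$

Note that $\int_{-R}^R\operatorname{Im}G(x,x;z_0)\,dE\lesssim1$. So Lemma 3.1, Theorem 3.2 and the Cauchy–Schwarz inequality give
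$$\big|\big(e^{-itH}f(H)\delta_0\big)(x)\big|\le\frac{C_f}K+C\Big(\int_{B\cup\Omega}|f(E)|^2\operatorname{Im}G(E+iy_0)\,dE\Big)^{1/2},\tag{3.2}$$
with $C$ independent of $f$.

*Proof of the Main Theorem, assuming Theorem 3.2.* Fix $K$ and let $t\to\infty$. By (2.9), $|\Omega|\to0$. Moreover
$$\pi^{-1}\operatorname{Im}G(\cdot+iy_0)=P_{y_0}*w+P_{y_0}*\mu_{\rm s}.$$
The first term tends to $w$ in $L^1(-R,R)$, and the second tends vaguely to $\mu_{\rm s}$. Hence, uniformly in $x$, the integral in (3.2) is at most
$$\pi\sup_{|Z|\le CK^{-1/8}}\int_Z|f|^2w\,dE+\pi\int|f|^2d\mu_{\rm s}+o(1).$$
Letting $K\to\infty$, and treating $x<0$ by reflection, we obtain
$$\limsup_{t\to\infty}\|e^{-itH}f(H)\delta_0\|_\infty\lesssim\|f\|_{L^2(\mu_{\rm s})}.\tag{3.3}$$

Put $\|\psi\|_*=\|\psi\|_\infty$ in case (J), and $\|\psi\|_*=\sup_x\|\psi\|_{L^2(x,x+1)}$ in case (S). Since $\|\psi\|_*\le\|\psi\|_2$, the vectors with $\|e^{-itH}\psi\|_*\to0$ form a closed subspace $\mathcal D$.

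Let $f_0\in L^2(\mu)$ have compact support in $(-R,R)$ and vanish $\mu_{\rm s}$-almost everywhere. Approximate it in $L^2(\mu)$ by Lipschitz functions supported in $[-R,R]$. Then (3.3) gives $f_0(H)\delta_0\in\mathcal D$. As $R$ is arbitrary, $P_{\rm ac}f(H)\delta_0\in\mathcal D$ for every $f\in C_c(\mathbb R)$.

On the half line $\delta_0$ is cyclic. On the line we may move the origin to any point $x'$, and the vectors $f(H)\delta_{x'}$ span a dense subspace. In both cases $\mathcal D$ contains the absolutely continuous subspace.

This proves the case $p=\infty$ for (J). For (S) we also use $\|\phi\|_\infty^2\lesssim\|\phi\|_*\|\phi\|_{H^1}$ and $\|e^{-itH}\psi\|_{H^1}\lesssim\|\psi\|_{H^1}$. Interpolation with the conserved $L^2$ norm gives the other $p$. ∎

## §4 Proof of Theorem 3.2

Let $B_0$ be the set of $E\in[-R,R]$ for which the following condition fails:
$$|G|,\ |G|^{-1},\ |m|,\ |G^D|,\ |M_+|,\ |M_-|\ \le K\quad\text{at }z_0.\tag{4.1}$$
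By (2.2) and (2.6), $|B_0|\lesssim1/K$. To each $E$ we attach a rectangle and a segment,
$$Q=\{z:|\operatorname{Re}z-E|\le y_0,\ y/2\le\operatorname{Im}z\le2y_0\},\qquad Q'=\{E+y_0\sigma+iy:|\sigma|\le\tfrac12\}.$$
The distance from $Q'$ to $\partial Q$ is $y/2$. For $z\in Q$,
$$e^{d(z,z_0)}\lesssim K,\qquad e^{d(z,z_1)}\lesssim K^6.\tag{4.2}$$
So for $E\notin B_0$ all the functions in (4.1), and also $u=(M_+-M_-)/2$, are $O(K^2)$ on $Q$.

We need two lemmas. The first describes the Green function on $Q$ and is proved in §5.

**Lemma 4.1.** *Let $E\in[-R,R]\setminus(B_0\cup\Omega)$. Then at least one of the following holds.*

1. *$|yu'|\lesssim1/K$ on $Q'$.*
2. *There are $A\in\mathbb C$ and $\tau\in\mathbb R$ such that $u(z)=Ae^{i\tau(z-E)}\big(1+O(K^{-3})\big)$ on $Q$.*

The second bounds the stationary set of an arbitrary Herglotz function and is proved in §6.

**Lemma 4.2.** *Let $k$ be any Herglotz function and $q=\operatorname{Im}k$. Let $t>0$, $\eta>0$, $0<y_0\le1$ and $Y\ge20R$, and suppose that $q(iY)\le tY/2$. Let $S$ be the set of $E\in[-R,R]$ such that*
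$$|q(z)-t\operatorname{Im}z|\le\eta\,ty_0\qquad\text{whenever }|z-(E+iy_0)|\le y_0/2 .\tag{4.3}$$
*Then $|S|\le CY\eta^{1/4}$, with an absolute constant $C$.*

*Proof of Theorem 3.2.* Define $S$ by (4.3), with $k$ given by (2.8) and $\eta=C_1K^{-1/2}$. The constant $C_1$ is chosen below, and $K_0$ is so large that $\eta\le1$. Put $B=B_0\cup S$.

We first bound $|S|$. We may assume that $S$ contains a point $E$. By the Herglotz representation, $q(E+ih)/h$ is nonincreasing in $h$. So $q(E+iY_0)\le2tY_0$, and then $q(iY_0)\lesssim t$ by (2.1). Lemma 2.1 gives $q(iY)\lesssim t\sqrt Y$ for $Y\ge Y_0$. Thus Lemma 4.2 applies with a fixed large $Y$, and $|B|\lesssim K^{-1/8}$.

Now let $E\in[-R,R]\setminus(B\cup\Omega)$. In case (1) of Lemma 4.1 the bound on $\mathcal I(E)$ is immediate. In case (2) put $u_0(z)=Ae^{i\tau(z-E)}$. On $Q$ we have $u_0=O(K^2)$ and $u-u_0=O(1/K)$. By Cauchy's estimate, on $Q'$ we have $yu_0'=O(K^2)$ and $yu'=yu_0'+O(1/K)$. Therefore
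$$|\mathcal I(E)|\lesssim|yu_0'(E+iy)|\,\big|\widehat\chi\big((t-\tau)y_0\big)\big|+1/K .\tag{4.4}$$

If $|\tau-t|\ge K^{-1/2}t$, then $|(t-\tau)y_0|\ge K^{1/2}$. Since $\widehat\chi$ decays rapidly, (4.4) is $O(1/K)$.

If $|\tau-t|<K^{-1/2}t$, then $\tau y\approx1$, so $|A|\approx|yu_0'(E+iy)|\lesssim K^2$. When $|A|\le1/K$, (4.4) is again $O(1/K)$. Otherwise $\log|A|=O(\log K)$, and (2.8) gives on $Q$
$$q(z)=\tau\operatorname{Im}z+O(\log K)=t\operatorname{Im}z+O(K^{1/2}).$$
Since $ty_0=K$, this implies $E\in S$ if $C_1$ is large enough. That was excluded. ∎

## §5 Proof of Lemma 4.1

In this section $\|\cdot\|$ is the norm of $L^2(\omega_{z_1})$, and $m_0=m(z_0)$. We know that $\beta(z_1)\le K^{-30}$. By (2.3) and (4.2), $\widetilde G$ and $\widetilde m$ vary by $O(K^{-27})$ on $Q$. Together with (4.1) this gives
$$G(z)=G(z_0)\big(1+O(K^{-24})\big)\ \text{ on }Q,\qquad\|\widetilde m-\widetilde m(z_0)\|\lesssim K^{-27}.\tag{5.1}$$

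**Step 1: the case $\operatorname{Im}m_0\le K^{-7}$.** By (2.1), $\operatorname{Im}m\lesssim K^{-6}$ on $Q$. By (5.1), Cauchy's estimate and (2.7), on $Q'$ we have
$$|yu'|\le\Big|\frac{yG'}G\Big||u|+|G|\,\big(\operatorname{Im}G^D\operatorname{Im}m\big)^{1/2}\lesssim K^{-22}+K\,(K^2K^{-6})^{1/2}\lesssim K^{-1}.$$
So (1) holds. From now on we assume $\operatorname{Im}m_0>K^{-7}$.

**Step 2: a factorization of the Weyl solution.** Put
$$r(z)=\frac{m_0-m(z)}{m(z)-\bar m_0},\qquad\text{so that}\quad|r|\le1,\quad r(z_0)=0,\quad1+r=\frac{2i\operatorname{Im}m_0}{m-\bar m_0}.$$
We have
$$|r|=|\widetilde m-\widetilde m(z_0)|\,|m_0+i|\,\frac{|m+i|}{|m-\bar m_0|},\qquad\frac{|m+i|}{|m-\bar m_0|}\le1+\frac{|\bar m_0+i|}{\operatorname{Im}m_0}\lesssim K^8 .$$
By (5.1), (2.3) and (4.2),
$$\|r\|\lesssim K^{-18},\qquad r=O(K^{-15})\ \text{ on }Q.\tag{5.2}$$

Let $v$ be the solution with $v(0)=1$ and $Dv(0)=\bar m_0$. Let $v^*$ be the solution with $v^*(0)=1$ and $Dv^*(0)=m_0$. Comparing initial data, we find
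$$(1+r)\xi=v^*+rv,\qquad v=\xi+(\bar m_0-m)\varphi.\tag{5.3}$$
From here on, solutions are evaluated at $x$ and regarded as functions of $z$. Thus $v^*(z)=\overline{v(\bar z)}$.

By (2.4), $\operatorname{Im}(\bar vDv)\le-\operatorname{Im}m_0<0$ when $\operatorname{Im}z\ge0$. So all zeros $\zeta_j$ of $v$ lie in the open lower half plane. The function $v$ is a polynomial or is entire of order at most $1/2$, so it is a constant times $\prod(1-z/\zeta_j)$. It follows that
$$|v^*|\le|v|\ \text{ in }\mathbb C_+,\qquad|v(s+ih)|\ \text{ is nondecreasing in }h\ge0.\tag{5.4}$$

Define
$$\Phi=\frac{v^*}v+r,\qquad\Psi=v^2\Phi=(1+r)\,v\,\xi .$$
Then $0<|\Phi|\le2$ in $\mathbb C_+$, and
$$u^2=\frac{G^2\,\Psi\,\Phi}{(1+r)^2}.\tag{5.5}$$
We will show that $\Psi$ is almost constant on $Q$, and that $\Phi$ is either very small or almost a plane wave.

**Step 3: the amplitude $\Psi$.** The Wronskian of $v$ and $\xi$ is $m-\bar m_0$. Hence
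$$\frac{2i\operatorname{Im}m_0}\Psi=\frac{m-\bar m_0}{v\xi}=\frac{D\xi}\xi-\frac{Dv}v .$$
The right side lies in $\mathbb C_+$, by (2.5) and the sign of $\operatorname{Im}(\bar vDv)$. So $\operatorname{Re}\Psi>0$, and $\log\Psi$ has bounded imaginary part.

On the real axis $\Psi=|v|^2(1+rv/\bar v)$, so $|\arg\Psi|\le\frac\pi2|r|$ almost everywhere. By (2.3), (4.2) and (5.2),
$$\|\log\Psi-\log\Psi(z_1)\|\lesssim K^{-18},\qquad\Psi(z)=\Psi(z_0)\big(1+O(K^{-15})\big)\ \text{ on }Q.\tag{5.6}$$
At $z_0$, (5.3) gives $\Psi=v\xi=\xi^2-2i\,G^D\operatorname{Im}m_0$. Also $|\xi|=|u/G|\le K^2$ there. Hence
$$|\Psi(z_0)|\lesssim K^4.\tag{5.7}$$

**Step 4: the phase $\Phi$.** The function $W=-\log|\Phi/2|$ is harmonic and nonnegative. Put $N=W(z_1)$.

If $N>K^7$, then $W\ge cK$ on $Q$ for some $c>0$, by (2.1) and (4.2). By (5.1), (5.2) and (5.5)–(5.7), $|u|^2\lesssim K^6e^{-cK}$ on $Q$. Then (1) follows from Cauchy's estimate. So we assume $N\le K^7$.

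On the real axis put
$$\ell(s)=-\log|\Phi(s)|=2\log|v(s)|-\log|\Psi(s)|.$$
The function $\log|v|$ is continuous up to the real axis, and $\log|\Psi|$ is the Poisson integral of its boundary values. So the measure representing $W$ has no singular part. For some $b\ge0$ we therefore have
$$-\log|\Phi(z)|=b\operatorname{Im}z+\int\ell\,d\omega_z,\qquad\int|\ell|\,d\omega_{z_1}\le N+\log2\lesssim K^7.\tag{5.8}$$

Let $I=[E-y_1,E+y_1]$. We claim that
$$\int_I|\ell|\,ds\lesssim y_1K^{-18}.\tag{5.9}$$
On the real axis $|v^*/v|=1$. So $|\ell|\le2|r|$ wherever $|r|\le\frac12$. The remaining set has $\omega_{z_1}$-measure $O(K^{-36})$, by (5.2). To bound $\ell$ on it we use the monotonicity in (5.4), and then (2.1) for $W$ and for $i\Psi$. For almost every $s\in I$ this gives
$$-\log2\le\ell(s)\le-\log|\Phi(s+iy_1)|+\log\Big|\frac{\Psi(s+iy_1)}{\Psi(s)}\Big|\le C(N+1)+|\log\Psi(s)-\log\Psi(z_1)|.$$
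With (5.2) and (5.6), we get $\int_I|\ell|\,d\omega_{z_1}\lesssim K^{-18}+K^7K^{-36}$. Since $ds\approx y_1d\omega_{z_1}$ on $I$, (5.9) follows.

Now write
$$-i\log\Phi(z)=\frac1\pi\int_I\frac{\ell(s)\,ds}{s-z}+F(z).$$
By (5.9), the first term is $O(K^{-18}y_1/y)=O(K^{-12})$ on $Q$. By (5.8), $F$ extends analytically to the disc $|z-E|<y_1$ and is real on its real diameter. For $|z-E|\le y_1/2$,
$$|F''(z)|=\frac2\pi\Big|\int_{\mathbb R\setminus I}\frac{\ell(s)\,ds}{(s-z)^3}\Big|\lesssim\frac{K^7}{y_1^2}.$$
Put $\tau=F'(E)/2$, which is real. Since $(y_0/y_1)^2=K^{-10}$, Taylor's formula gives
$$\Phi(z)=e^{iF(E)}e^{2i\tau(z-E)}\big(1+O(K^{-3})\big)\quad\text{on }Q.$$
Insert this in (5.5), together with (5.1), (5.2) and (5.6). Taking the square root on the connected set $Q$, we obtain (2). ∎

## §6 Proof of Lemma 4.2

Dividing $k$ by $t$, we may assume $t=1$. The set $S$ is compact, and we may assume that it is not empty. There are $b\ge0$ and a positive measure $\nu$ such that
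$$\frac{q(z)}{\operatorname{Im}z}=b+\int\frac{d\nu(s)}{|s-z|^2},\qquad k'(z)=b+\int\frac{d\nu(s)}{(s-z)^2}.\tag{6.1}$$
Put $Z(z)=1+25\eta-k'(z)$. By (6.1), $|k'(iY)|\le q(iY)/Y\le\frac12$. So
$$|Z(iY)|\ge\tfrac12.\tag{6.2}$$

Let $E\in S$ and $z_0=E+iy_0$. By (4.3) and the gradient estimate for the harmonic function $q(z)-\operatorname{Im}z$,
$$|q(z_0)/y_0-1|\le\eta,\qquad|k'(z_0)-1|\le\tfrac8\pi\eta\le3\eta .$$
Hence
$$|Z(z_0)|\le28\eta,\qquad\int\frac{y_0^2\,d\nu(s)}{|s-z_0|^4}=\frac12\Big(\frac{q(z_0)}{y_0}-\operatorname{Re}k'(z_0)\Big)\le2\eta.\tag{6.3}$$

The following claim is the complex form of convexity mentioned in §1.

**Claim.** *Let $E\in S$ and $\operatorname{Im}z\ge\max(y_0,|\operatorname{Re}z-E|)$. Then $|Z(z)|\ge\eta/2$ and $|\arg Z(z)|<3\pi/4$.*

*Proof.* Write $\zeta=z-E=|\zeta|e^{i\theta}$, so that $\pi/4\le\theta\le3\pi/4$. For real $\sigma\ne0$ and $\varrho=|\zeta|/\sigma$, a direct computation gives
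$$\operatorname{Im}\Big[e^{-i\theta}\Big(\frac1{\sigma^2}-\frac1{(\sigma-\zeta)^2}\Big)\Big]=-\frac{\varrho^2\sin\theta\,(\varrho^2-4\varrho\cos\theta+3)}{\sigma^2\,|1-\varrho e^{i\theta}|^4}\le0.\tag{6.4}$$
The sign follows from $16\cos^2\theta\le8<12$.

With $\sigma=s-E$, (6.1) gives
$$\frac{q(z_0)}{y_0}-k'(z)=\int\Big(\frac1{\sigma^2+y_0^2}-\frac1{(\sigma-\zeta)^2}\Big)d\nu(s).$$
For $|\sigma|\ge y_0$, replacing $(\sigma^2+y_0^2)^{-1}$ by $\sigma^{-2}$ changes the integrand by at most $2y_0^2|s-z_0|^{-4}$. For $|\sigma|<y_0$, the integrand has modulus at most $2y_0^{-2}\le8y_0^2|s-z_0|^{-4}$. By (6.3) these errors contribute at most $16\eta$ in total. Using (6.4) for the rest, and $|q(z_0)/y_0-1|\le\eta$, we get
$$\operatorname{Im}\big(e^{-i\theta}Z(z)\big)\le-25\eta\sin\theta+17\eta<-\eta/2 .$$
So $|Z(z)|\ge\eta/2$ and $\arg Z(z)\in(\theta-\pi,\theta)$. ∎

Put $\gamma(s)=\max(y_0,\operatorname{dist}(s,S))$. Let $\Gamma$ be the curve $z=s+i\gamma(s)$, oriented from left to right. By the Claim, the principal branch of $Z^{-1/4}$ is analytic and bounded on and above $\Gamma$, with $|\arg Z^{-1/4}|<3\pi/16$. The point $iY$ lies above $\Gamma$. By the residue theorem,
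$$\int_\Gamma Z(z)^{-1/4}\frac{dz}{z^2+Y^2}=\frac\pi Y\,Z(iY)^{-1/4}.\tag{6.5}$$

There is little cancellation in this integral. Indeed, almost everywhere on $\Gamma$,
$$\Big|\arg\frac{dz}{z^2+Y^2}\Big|\le\frac\pi4+\frac\pi{32}.\tag{6.6}$$
To see this, consider three ranges of $s$.

- For $|s|\le2R$ we have $|\arg dz|\le\pi/4$ and $|z|^2\le13R^2\le\frac{13}{400}Y^2$. This gives (6.6).
- For $s>2R$ we have $\arg dz=\pi/4$ and $|\gamma(s)-s|\le R$. Hence $\operatorname{Im}(z^2+Y^2)\ge s^2$ and $\operatorname{Re}(z^2+Y^2)\ge Y^2-\frac52Rs\ge-s^2/256$. So $0<\arg(z^2+Y^2)<\frac\pi2+\frac\pi{32}$, which gives (6.6).
- The range $s<-2R$ is symmetric.

The integrand in (6.5) therefore has argument at most $15\pi/32$ in modulus. Take real parts and keep only the part $S+iy_0$ of $\Gamma$. There $|z^2+Y^2|\le2Y^2$, and $|Z|\le28\eta$ by (6.3). With (6.2) we obtain
$$\cos\Big(\frac{15\pi}{32}\Big)\frac{|S|}{2Y^2(28\eta)^{1/4}}\le\frac{2^{1/4}\pi}Y .$$
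This proves Lemma 4.2, and with it Theorem 3.2 and the Main Theorem. ∎

## §7 Proof of Theorem 1.1

In this section and the next, take $R=\|H\|+1$ and a fixed Lipschitz $f$ with $0\le f\le1$, supported in $[-R,R]$ and equal to $1$ on the spectrum. Put $\varpi(\varepsilon)=\sup_{|Z|\le\varepsilon}\mu(Z)$. The function $\pi^{-1}\operatorname{Im}G(\cdot+iy_0)$ is an average of translates of $\mu$. So for every measurable set $Z$,
$$\int_Z\operatorname{Im}G(E+iy_0)\,dE\le\pi\varpi(|Z|).\tag{7.1}$$

Now assume the hypotheses of Theorem 1.1, and let constants depend also on $A$ and $\alpha$. Comparing $w$ with its average over intervals of length $h$, we get $\varpi(\varepsilon)\le Ah^\alpha+\varepsilon/h$. Taking $h=\sqrt\varepsilon$ gives
$$\varpi(\varepsilon)\lesssim\varepsilon^{\alpha/2}.\tag{7.2}$$

It remains to bound $|\Omega|$. Let $G_1(z)=G(1,0;z)$. For $0<|h|\le1$ write $\Delta F(s)=F(s+h)-F(s)$, using boundary values. The functions $\Delta G$ and $\Delta G_1$ are Stieltjes transforms of $\Delta w_0$ and $\Delta w_1$. By the weak $L^1$ bound for the Hilbert transform,
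$$|\Delta G|+|\Delta G_1|\le|h|^{2\alpha/3}$$
outside a set of measure $O(|h|^{\alpha/3})$. By (2.2) applied to $-1/G$, we have $|G|\ge|h|^{\alpha/3}$ on $[-R,R]$ outside another such set.

Since $m=-a_0G_1/G$, we have $\widetilde m=G/(iG-a_0G_1)$, and the denominator has modulus at least $|G|$. Therefore
$$|\Delta\widetilde m|\lesssim\frac{|\Delta G|+|\Delta G_1|}{|G|},\qquad|\Delta\widetilde G|\le|\Delta G|.$$
As $\widetilde m$ and $\widetilde G$ are bounded, it follows that
$$\int_{-R}^R\big(|\Delta\widetilde G|^2+|\Delta\widetilde m|^2\big)ds\lesssim|h|^{\alpha/3}.$$
This holds trivially for $|h|>1$ as well.

The mean minimizes the quadratic deviation, so $\operatorname{osc}(F,E+iy_1)^2\le\int|F(E+h)-F(E)|^2P_{y_1}(h)\,dh$. Hence
$$\int_{-R}^R\beta(E+iy_1)^2dE\lesssim y_1^{\alpha/3},\qquad|\Omega|\lesssim K^{60}(K^6/t)^{\alpha/3}\le K^{62}t^{-\alpha/3}.$$
For large $t$ choose $K=t^{\alpha/200}$. Then $|B\cup\Omega|\lesssim K^{-1/8}$. By (3.2), (7.1) and (7.2),
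$$|(e^{-itH}\delta_0)(x)|\lesssim K^{-\alpha/32}=t^{-\alpha^2/6400}\qquad(x\ge0).$$
For $x<0$ we reflect and use $w_{-1}$. For bounded $t$ the claim follows from unitarity. ∎

## §8 Proof of Theorem 1.2

Let $m_-=-1/G-m$ be the Weyl function of the left half line. It is a Herglotz function. The operator $H$ is *reflectionless* on a set $\Sigma$ if $m=-\overline{m_-}$ almost everywhere on $\Sigma$. This property is invariant under shifts and under reflection of $\mathbb Z$, see [R]. It implies that $G$ is purely imaginary on $\Sigma$, so $\pi w=|G|>0$ almost everywhere there.

For bounded $\Sigma$ put
$$\Theta(h)=\int_\Sigma\omega_{E+ih}(\mathbb R\setminus\Sigma)\,dE=\tfrac12\|P_h*1_\Sigma-1_\Sigma\|_1 .$$
Then $\Theta(h)\to0$ as $h\to0$. Put also $\varpi_*(\varepsilon)=\sup_n\sup_{|Z|\le\varepsilon}\mu_{n,n}(Z)$.

**Lemma 8.1.** *Let $H$ be reflectionless on a bounded set $\Sigma$ which carries all the measures $\mu_{n,n}$. For $K\ge K_0$ and $t\ge K^6$,*
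$$\|e^{-itH}:\ell^1\to\ell^\infty\|^2\lesssim K^{-1}+\varpi_*\Big(CK^{-1/8}+8K^{60}\Theta(K^6/t)+K\Theta(K/t)\Big).$$

*Proof.* Let $F_1,F_2$ be analytic and bounded by $1$, with $F_1+\overline{F_2}=0$ on $\Sigma$. In $L^2(\omega_z)$ the function $F_1-F_1(z)$ is orthogonal to $F_1(z)+\overline{F_2}$. Hence
$$\operatorname{osc}(F_1,z)^2\le\|F_1+\overline{F_2}\|^2_{L^2(\omega_z)}\le4\,\omega_z(\mathbb R\setminus\Sigma).\tag{8.1}$$
This applies to $F_1=F_2=\widetilde G$, and to $F_1=\widetilde m$, $F_2=(m_-+i)^{-1}$. By Chebyshev's inequality, $|\Omega\cap\Sigma|\le8K^{60}\Theta(y_1)$.

On $B\cup(\Omega\cap\Sigma)$ we bound the integral in (3.2) by (7.1). For the rest we have
$$\int_{\mathbb R\setminus\Sigma}\operatorname{Im}G(E+iy_0)\,dE=\pi\int_\Sigma\omega_{s+iy_0}(\mathbb R\setminus\Sigma)\,d\mu(s)\le\frac\pi K+\pi\varpi\big(K\Theta(y_0)\big).$$
The last step splits $\Sigma$ according to whether the integrand exceeds $1/K$. The same bounds hold for all shifts and reflections of $H$. ∎

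So the norm tends to zero whenever $\varpi_*(\varepsilon)\to0$ as $\varepsilon\to0$. We verify this, and the hypotheses of the lemma, in the two cases.

*Case (1).* Remling's theorem [R] states that every right limit of a bounded half line Jacobi matrix with $\inf a_n>0$ is reflectionless on the essential support of the absolutely continuous spectrum of that matrix. For a whole line operator, the essential support is the union of those of its two halves.

By almost periodicity, each element of the hull is both a right limit and a left limit of any other. So each is reflectionless on the essential support of any other. Since $w>0$ almost everywhere on a set of reflectionlessness, all these supports coincide up to null sets. Call the common set $\Sigma$. By hypothesis it carries all the spectral measures.

Let $H_j\to H_\infty$ in the hull, with corresponding functions $G_j,G_\infty$ and densities $w_j,w_\infty$. Then $G_j\to G_\infty$ locally uniformly in $\mathbb C_+$. Put $F_j=\widetilde G_j-\widetilde G_\infty$, so $|F_j|\le2$. By Fubini's theorem and (8.1), for every $h>0$,
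$$\int_\Sigma|F_j|^2ds\le4\Theta(h)+\int_\Sigma\|F_j\|^2_{L^2(\omega_{E+ih})}\,dE\le20\,\Theta(h)+\int_\Sigma|F_j(E+ih)|^2dE .$$
Let $j\to\infty$ and then $h\to0$. We get $F_j\to0$ in $L^2(\Sigma)$, so $w_j\to w_\infty$ in measure on $\Sigma$. All these densities have integral $1$ over $\Sigma$, so Scheffé's lemma gives convergence in $L^1$.

The hull is compact. Hence its densities form a compact subset of $L^1$, which is uniformly integrable. This gives $\varpi_*(\varepsilon)\to0$.

*Case (2).* Here constants may depend on $\Sigma$. We show that
$$\varpi_*(\varepsilon)\lesssim\varepsilon^c\quad\text{for some }c>0.\tag{8.2}$$
The argument is the covering proof of the reverse Hölder inequality [CF]. Put
$$T(\lambda)=\mu_{\rm s}(\mathbb R)+\int_{w>\lambda}w\,ds,$$
and let $\lambda\ge1/\operatorname{diam}\Sigma$. Let $X$ be the set of $E\in\Sigma$ such that $\mu([E-h,E+h])>2\lambda h$ for some $h>0$. By differentiation of measures, $T(\lambda)\le\mu(X)$.

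For $E\in X$ choose such an $h$ larger than one fifth of their supremum, and put $I=[E-h,E+h]$. Then $h\le\operatorname{diam}\Sigma$, $\mu(I)>2\lambda h$ and $\mu(5I)\le10\lambda h$.

The imaginary part of $\log G$ is bounded by $\pi$. By (2.3), Chebyshev's inequality and homogeneity, there is a set $I'\subset I\cap\Sigma$ with $|I'|\ge\kappa h/2$ on which
$$\pi w=|G|\approx|G(E+ih)|.$$
Now $|G(E+ih)|\ge\mu(I)/(2h)>\lambda$. Also $h|G(E+ih)|\lesssim\mu(I')\le10\lambda h$. So $c_1\lambda<w\le c_2\lambda$ on $I'$, with constants $0<c_1<1<c_2$.

By Vitali's lemma there are disjoint intervals $I_j$ of this kind, with radii $h_j$, such that the $5I_j$ cover $X$. Therefore
$$T(c_2\lambda)\le T(\lambda)\le10\lambda\sum h_j\le C\sum\int_{I_j'}w\,ds\le C\big(T(c_1\lambda)-T(c_2\lambda)\big).$$
Thus $T(c_2\lambda)\le\frac C{C+1}T(c_1\lambda)$. Since $T\le1$, iteration shows that $T$ decays like a negative power of $\lambda$. Finally $\varpi(\varepsilon)\le\lambda\varepsilon+T(\lambda)$, and we take $\lambda=\varepsilon^{-1/2}$. The constants are the same for all shifts of $H$, so (8.2) holds.

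Suppose in addition that $\sum|g_j|^\vartheta<\infty$. We have $\Theta(h)=\int_{\mathbb R\setminus\Sigma}\omega_{E+ih}(\Sigma)\,dE$ and
$$\omega_{E+ih}(\Sigma)\lesssim\big(h/\operatorname{dist}(E,\Sigma)\big)^{1-\vartheta}.$$
So the gap $g_j$ contributes $O(h^{1-\vartheta}|g_j|^\vartheta)$ to $\Theta(h)$. For small $h$, the two unbounded components contribute $O(h\log(1/h))$. Hence $\Theta(h)\lesssim h^{1-\vartheta}$. Lemma 8.1 with $K=t^{(1-\vartheta)/70}$, together with (8.2), gives a power rate. ∎

## §9 Proof of Proposition 1.3

We use Zygmund's construction of sets of uniqueness of positive measure [Z, Ch. IX]. For $j\ge1$ choose a smooth $2\pi$-periodic function $\chi_j(s)=\sum_nc_{j,n}e^{ins}$ with $c_{j,0}=1$, which vanishes outside a fraction $2^{-j-1}$ of each period. Choose integers $T_j\to\infty$ such that
$$\rho(T_j/2)\sum_n|c_{j,n}|\to0.$$
The compact set
$$\Sigma=\{s\in[0,2\pi]:\chi_j(T_js)=0\text{ for all }j\}$$
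has measure at least $\pi$. Let $\mu$ be normalized Lebesgue measure on $\Sigma$. Let $H$ be the half line Jacobi matrix with spectral measure $\mu$. It is bounded and has purely absolutely continuous spectrum.

Suppose that $\psi=f(H)\delta_0$ satisfies $\|e^{-itH}\psi\|_\infty=O(\rho(|t|))$. Then so does
$$F(t)=(e^{-itH}\psi)(0)=\int e^{-its}f(s)\,d\mu(s).$$
Since $\chi_j(T_js)=0$ on $\Sigma$, we have $\sum_nc_{j,n}F(t-nT_j)=0$. For fixed $t$ and large $j$, this gives
$$|F(t)|\le C\rho(T_j/2)\sum_{n\ne0}|c_{j,n}|\to0 .$$
So $F\equiv0$. Hence $f=0$ in $L^2(\mu)$, and $\psi=0$. ∎
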